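# Almost linear size-Ramsey numbers for grids, planar graphs and hyperfinite classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kamčev, Liebenau, Wood and Yepremyan proved that graphs of bounded degree and bounded treewidth have linear size-Ramsey number, and asked about grids and bounded-degree planar graphs. We prove that in every hereditary hyperfinite class of bounded degree, the $n$-vertex graphs of treewidth $w$ have size-Ramsey number $O(nw^{\varepsilon})$, for every $\varepsilon>0$ and any fixed number of colours. This contains their theorem. It also gives the bound $n^{1+o(1)}$ for grids, where the best previous bound was $O(n^{5/4})$, and for planar graphs of bounded maximum degree $\Delta$, where it was $n^{3/2-1/(2\Delta)+o(1)}$.

## 1. Introduction

The *size-Ramsey number* $\hat r_q(H)$ is the least number of edges in a graph $G$ such that every $q$-colouring of $E(G)$ contains a monochromatic copy of $H$.

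### Previous results

Let $H$ have $n$ vertices, bounded maximum degree $\Delta$, and treewidth $w$.

- **Bounded treewidth.** Kamčev, Liebenau, Wood and Yepremyan [15] proved $\hat r_2(H)=O(n)$. Berger et al. [2] proved this for any number of colours, and Hunter and Sudakov [14] proved an induced version.
- **Growing treewidth.** Draganić, Kaufmann, Munhá Correia, Petrova and Steiner [10] proved $\hat r_q(H)=O(nw\log n)$, and the logarithm can be removed using [9]. For $w\ge e^{\sqrt{\log n}}$ they proved $\hat r_q(H)=\tilde O(nw^{1-1/\Delta})$. This gives $\tilde O(n^{3/2-1/(2\Delta)})$ for planar graphs and all proper minor-closed classes.
- **The square grid.** Conlon, Nenadov and Trujić [8] proved the bound $O(n^{5/4})$, improving the bound $n^{3/2+o(1)}$ of [6].

For arbitrary bounded-degree graphs, linearity fails [19], and the best upper bound is $n^{2-2/\Delta+O(\Delta^{-2})}$ [4].

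### New results

A class $\mathcal C$ of graphs is *hereditary* if it is closed under taking induced subgraphs. It is *hyperfinite* if for every $\gamma>0$ there is $K$ such that every $H\in\mathcal C$ has a set of at most $\gamma|V(H)|$ vertices whose deletion leaves components of order at most $K$.

**Theorem 1.** *Let $\mathcal C$ be a hereditary hyperfinite class of graphs of maximum degree at most $\Delta$. For all $q\ge2$ and $\varepsilon>0$ there is a constant $C$ such that the following holds for all integers $n\ge w\ge1$. There is a graph $G$ with at most $Cnw^\varepsilon$ vertices and maximum degree at most $Cw^\varepsilon$ such that, in every $q$-colouring of $E(G)$, one colour class contains every $H\in\mathcal C$ with at most $n$ vertices and treewidth at most $w$.*

*In particular, $\hat r_q(H)=O_{\mathcal C,q,\varepsilon}\big(|V(H)|\cdot \mathrm{tw}(H)^\varepsilon\big)$ for all $H\in\mathcal C$ and all $\varepsilon>0$.*

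A hereditary class whose $n$-vertex members have treewidth $O(n^{1-c})$, for some $c>0$, is hyperfinite. This is the argument of Lipton and Tarjan [17]. Split each component of order $p>K$ into components of order at most $p/2$ by deleting $O(p^{1-c})$ vertices, charge $O(p^{-c})$ to each of its vertices, and repeat. Each vertex is charged $O(K^{-c})$ in total.

Thus Theorem 1 applies to graphs of bounded degree and bounded treewidth, where it gives Theorems 1.1 and 1.2 of [15] and the multicolour theorem of [2]. By [1], it applies to the bounded-degree graphs in any proper minor-closed class. Finite subgraphs of a lattice of fixed dimension are also hyperfinite: in each coordinate, delete the least populated residue class modulo a large constant.

**Corollary 2.** *Fix $q$ and $\Delta$. Then $\hat r_q(H)\le n^{1+o(1)}$ for all $n$-vertex graphs $H$ of maximum degree at most $\Delta$ that are planar, or more generally exclude a fixed minor. The $n$-vertex grids of any fixed dimension have size-Ramsey number $n^{1+o(1)}$.*

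The questions in [15] ask whether these numbers are linear for square grids and bounded-degree planar graphs. Corollary 2 shows that the exponent is $1$, but does not settle exact linearity. In the generality of Theorem 1, the dependence on treewidth cannot be improved.

**Proposition 3.**

*(a) For every positive function $f(w)=w^{o(1)}$ there is a hereditary hyperfinite class of maximum degree $3$ on which $\hat r_2(H)/\big(|V(H)|f(\mathrm{tw}(H))\big)$ is unbounded.*

*(b) For $\varepsilon<1/12$, the bound $\hat r_2(H)=O(|V(H)|\,\mathrm{tw}(H)^\varepsilon)$ fails for cubic graphs. So hyperfiniteness cannot be omitted.*

### Outline

A vertex of the host graph carries a word of length about $N$, and adjacent vertices have words that differ in a small fraction of the coordinates. To embed $H$, we give each vertex a small set of *masked* coordinates. For almost every coordinate $j$, deleting the vertices at which $j$ is masked will break $H$ into bounded *cells*. All vertices of a cell receive the same letter in coordinate $j$.

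Adjacent vertices then get close words, while the letter of a cell affects only boundedly many edges of $H$. The latter fact lets us choose the letters by dependent random choice. The main step, Lemma 9, shows that the masks can be chosen consistently with a single colour.

To obtain $w^\varepsilon$ rather than $n^\varepsilon$, we take a product with a power of an expander. Powers of expanders were used as hosts in [5, 15, 2], and tree-partitions of growing width were used in [10].

## 2. Tools

Throughout, $\Delta\ge2$ and $k=\Delta+1$. The *density* of $A\subseteq W$ is $|A|/|W|$. Besides Ramsey's theorem, the minimax theorem, Hoeffding's inequality and the expander mixing lemma, the proof of Theorem 1 uses three published results.

**(T1)** (Distel and Wood [9].) Let $H$ have at most $n$ vertices, maximum degree at most $\Delta$ and treewidth at most $w$, where $1\le w\le n$. Then there is a tree $T$ with $\Delta(T)\le6\Delta$ and $2\le|V(T)|\le2n/w$, and a partition of $V(H)$ into *bags* of size at most $36\Delta w$ indexed by $V(T)$, such that adjacent vertices lie in equal or adjacent bags.

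This follows from Theorem 2 of [9], adding an empty bag if necessary. It is trivial for edgeless graphs.

**(T2)** (Friedman and Pippenger [13].) Suppose that in a non-empty graph, every vertex set $X$ with $1\le|X|\le2p-2$ has at least $s|X|$ neighbours. Then the graph contains every tree with at most $p$ vertices and maximum degree less than $s$.

**(T3)** (Friedman [12].) For every $\lambda>0$ there is $D$ such that, for all large $M$, some $D$-regular graph on $M$ vertices has all eigenvalues but the largest at most $\lambda D$ in absolute value.

### 2.1 Fragmentation

The fractional statement in the first half of the next proof is known [20, 11]. The second half uses correlated sampling to bound the number of sets.

**Lemma 4.** *Let $\mathcal C$ be as in Theorem 1 and let $0<\delta<1$. There are $d$ and $K$ such that every $H\in\mathcal C$ has sets $X_1,\dots,X_d\subseteq V(H)$ for which every component of every $H-X_i$ has order at most $K$, and every vertex lies in at most $\delta d$ of the sets.*

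**Proof.** Put $\gamma=\delta/(2(\Delta+2)^2)$ and $B=\lceil3\Delta/\gamma\rceil$. Take $K$ from the definition of hyperfiniteness with parameter $\gamma/(3B^B)$. Call $X$ *fragmenting* if all components of $H-X$ have order at most $K$.

Let $\mu$ be a probability measure on $V(H)$. We find a fragmenting set of weight at most $\gamma$. Delete all vertices of weight zero, and every vertex $v$ that has a neighbour of weight greater than $B\mu(v)$. This costs at most $\Delta/B\le\gamma/3$. The values of $\lfloor\log_B\mu(v)\rfloor$ at the ends of a remaining edge differ by at most one. Delete the lightest residue class of these values modulo $B$, at cost at most $1/B\le\gamma/3$. Within each remaining component, weights now differ by a factor of at most $B^B$. Each component belongs to $\mathcal C$, so we can fragment them all at further cost at most $\gamma/3$.

By the minimax theorem, there is therefore a random fragmenting set $X$ with $\Pr(v\in X)\le\gamma$ for all $v$. Let $p(S)$ be the probability that $S$ is the vertex set of a component of $H-X$.

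Each vertex lies in at most $Z=Z(\Delta,K)$ connected sets of size at most $K$. Put $Q=\lceil Z/\gamma\rceil$ and $\gamma'=(\Delta+2)\gamma\le1/2$. Form a multiset with $\lfloor Qp(S)\rfloor$ copies of each $S$. Every vertex lies in at most $Q$ members. Every closed neighbourhood $N[v]$ is contained in at least
$$Q(1-(\Delta+1)\gamma)-Z\ge(1-\gamma')Q$$
members. Hence at most $(\Delta+1)\gamma'Q$ members meet $N[v]$ without containing it.

Greedily label the members with $KQ$ labels so that intersecting members have distinct labels. For each of the $d=(KQ)!$ orderings $\pi$ of the labels, assign every vertex to the first member containing it. Let $X_\pi$ be the set of vertices having a neighbour assigned to a different member. Each $X_\pi$ is fragmenting.

Suppose that, among the members meeting $N[v]$, the first label belongs to a member containing $N[v]$. Then all of $N[v]$ is assigned to that member, so $v\notin X_\pi$. For uniformly random $\pi$, this fails with probability at most $(\Delta+1)\gamma'/(1-\gamma')\le\delta$. ∎

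### 2.2 Dependent random choice

The next lemma is a variant of hypergraph dependent random choice [16, 7]. It is important that $\alpha'$ does not depend on $L$, and that no constant depends on $|E|$.

**Lemma 5.** *For all integers $h,s\ge1$ and all $\alpha,\eta\in(0,1]$ there is $\alpha'>0$ with the following property. Let $E$ be a non-empty finite set with a symmetric reflexive relation "close", in which each element is close to at most $L$ elements. Let $\Omega_1,\dots,\Omega_h$ be finite sets with*
$$P:=\prod_i|\Omega_i|\ge L^{s-1}/\alpha'.$$
*Put $W_i=E\times\Omega_1\times\dots\times\Omega_i$, and let $A\subseteq W_h$ have density at least $\alpha$. Then there are sets $A_i\subseteq W_i$, for $0\le i\le h$, of density at least $\alpha'$, such that $A_h=A$ and the following holds for $1\le i\le h$.*

*Any family of at most $s$ elements of $A_{i-1}$ with pairwise close $E$-coordinates has at least $P^{-\eta}|\Omega_i|$ common extensions. Here a common extension is an $\omega\in\Omega_i$ such that $(x,\omega)\in A_i$ for every $x$ in the family.*

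**Proof.** Put $t=\lceil s/\eta\rceil$, $\alpha_h=\alpha$, $\alpha_{i-1}=\alpha_i^t/2$ and $\alpha'=\alpha_0$. Suppose $A_i$ has been defined and has density at least $\alpha_i$. Choose $\omega_1,\dots,\omega_t\in\Omega_i$ uniformly and independently, and let
$$B=\{x\in W_{i-1}:(x,\omega_l)\in A_i\text{ for all }l\}.$$
By convexity, $\mathbb E|B|\ge2\alpha_{i-1}|W_{i-1}|$.

Call an $s$-tuple from $W_{i-1}$, with repetitions allowed, *bad* if its $E$-coordinates are pairwise close and it has fewer than $P^{-\eta}|\Omega_i|$ common extensions. There are at most $|W_{i-1}|(LP)^{s-1}$ bad tuples. Each lies in $B$ with probability at most $P^{-\eta t}\le P^{-s}$. So the expected number of bad tuples in $B$ is at most $\alpha'|W_{i-1}|$.

Delete one element from each bad tuple in $B$. For some outcome this leaves a set $A_{i-1}$ of density at least $\alpha_{i-1}$. ∎

### 2.3 Reverse hypercontractivity

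The following is a form of reverse hypercontractivity; see Mossel, Oleszkiewicz and Sen [18]. We include a short proof.

**Lemma 6.** *Let $0<\theta<1$ and $r=\lceil\theta^{-2}\rceil+1$. Let $(U_j,V_j)$, $j\in[N]$, be independent pairs of finitely valued random variables satisfying*
$$\Pr(U_j=u,V_j=v)\ge\theta\Pr(U_j=u)\Pr(V_j=v)$$
*for all $j,u,v$. Write $U=(U_j)_j$ and $V=(V_j)_j$. Then, for all sets $A$ and $B$,*
$$\Pr(U\in A,\ V\in B)\ge\big(\Pr(U\in A)\Pr(V\in B)\big)^r.$$

**Proof.** We show that $\mathbb E[f(U)^rg(V)^r]\ge(\mathbb Ef(U)\,\mathbb Eg(V))^r$ for all $f,g\ge0$. By integrating out one pair at a time, it suffices to treat $N=1$.

Normalise so that $f(U)=1+x$ and $g(V)=1+y$, where $x,y\ge-1$ have mean zero. Write $x_+$ and $x_-$ for the positive and negative parts, and put
$$\Phi(x)=\frac{\mathbb Ex_+^2}{2\theta}+\frac{\theta\,\mathbb Ex_-^2}{2},\qquad \Sigma=\Phi(x)+\Phi(y).$$

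Under any coupling of $U$ and $V$, the AM–GM inequality gives $\mathbb E[xy]\ge-\mathbb E[x_+y_-+x_-y_+]\ge-\Sigma$. Bernoulli's inequality then gives $\mathbb E(fg)^r\ge1-r\Sigma$.

For $x\ge0$ we have $(1+x)^r\ge1+rx+\binom r2x^2$. For $x\ge-1$ we have
$$(1+x)^r\ge(1+x)(1+(r-1)x)=1+rx+(r-1)x^2.$$
By the choice of $r$, these imply $\mathbb Ef^r\ge1+(r/\theta)\Phi(x)$, and similarly for $g$. So under the independent coupling, $\mathbb E(fg)^r\ge1+r\Sigma/\theta$.

The law of $(U,V)$ is $\theta$ times the independent coupling plus $1-\theta$ times another coupling. Hence
$$\mathbb E(fg)^r\ge\theta(1+r\Sigma/\theta)+(1-\theta)(1-r\Sigma)\ge1.\qquad∎$$

### 2.4 Two lemmas about trees

Regard $[R]^{q+1}$ as the set of leaves of the complete $R$-ary tree of depth $q+1$. Let $0\le i<i'\le q$. An ordered $2k$-tuple of leaves has *shape* $(i,i')$ if any two leaves in the same half of the tuple have longest common prefix of length $i'$, and any two in different halves have longest common prefix of length $i$.

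**Lemma 7.** *There is $R=R(q,k)$ such that every $q$-colouring of the pairs of leaves has a monochromatic $2k$-tuple of some shape.*

**Proof.** Colour each set $\{x_1<\dots<x_{2q+2}\}\subseteq[R]$ by the vector $(c_0,\dots,c_q)$, where $c_i$ is the colour of the pair
$$(x_1,\dots,x_{q+1}),\qquad(x_1,\dots,x_i,x_{q+2},\dots,x_{2q+2-i}).$$
For large $R$, Ramsey's theorem gives a large set $Y$ on which this vector is constant.

Label the non-root nodes of the complete $k$-ary tree of depth $q+1$, in depth-first preorder, by increasing elements of $Y$. Leave the largest $q$ elements of $Y$ unused. Reading labels along root-to-leaf paths gives the leaves of a $k$-ary subtree of the $R$-ary tree. Two of these leaves with longest common prefix of length $i$ have colour $c_i$.

By pigeonhole, $c_i=c_{i'}$ for some $i<i'$. The subtree contains a $2k$-tuple of shape $(i,i')$. ∎

**Lemma 8.** *Let $\Lambda$ be a $D'$-regular bipartite multigraph with $M'$ vertices on each side. Suppose its biadjacency matrix has second singular value at most $\alpha D'/(4s)$. Then every set of edges of density at least $\alpha$ contains every tree with maximum degree less than $s$ and at most $\alpha M'/(8s)$ vertices.*

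**Proof.** The given edges contain a non-empty subgraph of minimum degree at least $\alpha D'/2$, counted with multiplicity. Let $X$ be a non-empty set in one side of this subgraph with $|X|\le\alpha M'/(4s)$, and let $Y$ be its neighbourhood there. If $|Y|<s|X|$, the expander mixing lemma gives
$$\frac{\alpha D'|X|}2\le\frac{D'|X||Y|}{M'}+\frac{\alpha D'}{4s}\sqrt{|X||Y|}<\frac{\alpha D'|X|}2,$$
a contradiction. Sets meeting both sides expand too, since their two parts have disjoint neighbourhoods. Now apply (T2). ∎

## 3. Choosing masks

Fix integers $b\ge2$ and $d\ge1$, and put
$$\delta=\tfrac12(2b)^{-\Delta-1}.\tag{1}$$
Note that $\delta$ does not depend on $d$.

We define a finite *template* graph $F$ with levels $1,\dots,2k$, recursively. The vertices of level $a$ are all triples $v=(a,I,S)$ in which $I\subseteq[d]$, $|I|\le\delta d$, and $S$ is a set of at most $\Delta$ vertices of lower levels. Join $v$ to each vertex of $S$. We write $a(v),I(v),S(v)$ for the three entries.

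Let $\mathcal T=[b]^N$. An element of $\mathcal T$ is a *mask*, and it *masks* the coordinates at which it equals $1$.

**Lemma 9.** *Let $0<\alpha\le1$, and let $N$ be a multiple of $b$ that is sufficiently large in terms of $\Delta,b,d,\alpha$. For every $\mathcal R\subseteq\mathcal T^{2k}$ of density at least $\alpha$, there are a map $\tau:V(F)\to\mathcal T$, a set $J\subseteq[N]$ of size $(1-1/b)N$, and a map $\kappa:J\to[d]$ such that:*

- **(M1)** *for each edge $uv$ of $F$, some tuple of $\mathcal R$ has $\tau(u)$ in position $a(u)$ and $\tau(v)$ in position $a(v)$;*
- **(M2)** *each $\tau(v)$ masks at most $2N/b$ coordinates;*
- **(M3)** *if $j\in J$ and $\kappa(j)\in I(v)$, then $\tau(v)$ masks $j$.*

**Proof.** List $V(F)$ as $v_1,\dots,v_\nu$ in non-decreasing order of level. Put $\theta=1/(2b\nu)$, and let $r$ be as in Lemma 6. We construct a random choice for which (M2) and (M3) fail with exponentially small probability, while (M1) holds with larger probability.

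*Step 1: one coordinate.* Choose $\kappa\in[d]$ uniformly. We define random variables $\sigma(v_1),\dots,\sigma(v_\nu)\in[b]$ in order, maintaining the following property.

> $(*)$ Given $\kappa$ and all earlier variables, if $\kappa\notin I(v)$, then $\sigma(v)$ takes each value with probability at least $1/(2b)$.

Suppose $v$ is next. Write $S=S(v)$ and $\sigma_S=(\sigma(u))_{u\in S}$. With probability at least $1-\Delta\delta\ge1/2$, the index $\kappa$ lies in no $I(u)$ with $u\in S$. By $(*)$, every value of $\sigma_S$ therefore has probability at least $\frac12(2b)^{-\Delta}$. Consequently
$$\zeta:=\Pr(\kappa\in I(v)\mid\sigma_S)\le2\delta(2b)^\Delta=\frac1{2b}.$$

Using fresh randomness, with probability $\theta$ choose $\sigma(v)$ uniformly. Otherwise, set $\sigma(v)=1$ if $\kappa\in I(v)$, and if $\kappa\notin I(v)$ choose $\sigma(v)=x$ with probability
$$\frac{1/b-\zeta\,\mathbf 1_{x=1}}{1-\zeta}.$$
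This preserves $(*)$. The construction also has the following three properties.

1. Given $\sigma_{S(v)}$, the variable $\sigma(v)$ is uniform on $[b]$.
2. Given $\kappa$ and all earlier variables, each value of $\sigma(v)$ has probability at least $\theta/b$.
3. $\Pr(\kappa\in I(v)\text{ and }\sigma(v)\ne1)\le\theta$.

*Step 2: $N$ coordinates.* Take $N$ independent copies $(\kappa(j),\sigma_j)$ of this experiment, and put $\tau(v)=(\sigma_j(v))_{j\in[N]}$.

Call $j$ *faulty* if some $v$ has $\kappa(j)\in I(v)$ and $\sigma_j(v)\ne1$. By property 3, this has probability at most $1/(2b)$. By property 1, each $\tau(v)$ is uniform. Hoeffding's inequality shows that, except with probability at most
$$(\nu+1)e^{-N/(2b^2)},\tag{2}$$
(M2) holds and at most $N/b$ coordinates are faulty. In that case (M3) holds for a suitable set $J$ of non-faulty coordinates.

*Step 3: the probability of (M1).* Choose $\eta\in(0,1]$, independent of $N$, so small that $\beta:=b^{-2kN\eta}$ satisfies
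$$\beta^{\nu r^\nu}\ge e^{-N/(4b^2)}.$$
Apply Lemma 5 to $\mathcal R$, with $E$ a single point and $s=\Delta$. For large $N$ we obtain non-empty sets $A_0,\dots,A_{2k}=\mathcal R$. Let $\mathcal U_a$ be the set of last entries of tuples in $A_a$.

Call $v$ *satisfied* if $\tau(v)\in\mathcal U_{a(v)}$ and (M1) holds for all edges $uv$ with $u\in S(v)$. The set $Y_v$ of values of $\tau(v)$ that make $v$ satisfied depends only on $\tau_{S(v)}=(\tau(u))_{u\in S(v)}$. We claim that
$$\text{if }\tau(u)\in\mathcal U_{a(u)}\text{ for all }u\in S(v),\text{ then }Y_v\text{ has density at least }\beta.\tag{3}$$

Indeed, for each $u\in S(v)$, take a tuple of $A_{a(u)}$ ending in $\tau(u)$ and extend it to a tuple of $A_{a(v)-1}$. If $S(v)$ is empty, take any one tuple of $A_{a(v)-1}$. These tuples have at least $\beta|\mathcal T|$ common extensions. Every tuple of $A_{a(v)}$ extends to a tuple of $\mathcal R$, so all these common extensions lie in $Y_v$. This proves (3).

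Let $\mathcal E_i$ be the event that $v_1,\dots,v_i$ are satisfied. Put $v=v_i$ and $S=S(v)$, and condition on $\tau_S$. The $N$ coordinates remain independent, the set $Y_v$ is now fixed, and $\tau(v)$ is uniform by property 1. By property 2, Lemma 6 applies to
$$U_j=(\kappa(j),\sigma_j(v_1),\dots,\sigma_j(v_{i-1})),\qquad V_j=\sigma_j(v).$$
If $\Pr(\mathcal E_{i-1}\mid\tau_S)>0$, then the hypothesis of (3) holds. So in all cases
$$\Pr(\mathcal E_i\mid\tau_S)\ge\big(\beta\Pr(\mathcal E_{i-1}\mid\tau_S)\big)^r.$$
Jensen's inequality gives $\Pr(\mathcal E_i)\ge(\beta\Pr(\mathcal E_{i-1}))^r$. Hence
$$\Pr(\mathcal E_\nu)\ge\beta^{r+r^2+\dots+r^\nu}\ge e^{-N/(4b^2)}.$$
For large $N$ this exceeds (2), so some outcome satisfies all three conditions. ∎

## 4. Proof of Theorem 1

### 4.1 Constants

The following constants depend only on $\mathcal C,\Delta,q,\varepsilon$. They are chosen in the order shown.

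1. Choose an integer $b>5$ with $6/(b-5)\le\varepsilon$. Define $\delta$ by (1), take $d,K$ from Lemma 4, and let $F$ be the template.
2. Take $R$ from Lemma 7 and put $\alpha_1=1/(2qR^{2k(q+1)})$. Take $N$ from Lemma 9 with $\alpha=\alpha_1$. Put $\mathcal T=[b]^N$ and $\alpha_2=\alpha_1/(b^{N|V(F)|}2^Nd^N)$.
3. Put
$$h=(1-1/b)N+2kb^N,\qquad p=(1-1/b)N+2kb^N(N+1).$$
Take $\alpha'$ from Lemma 5 with this $h$ and with $s=K\Delta$, $\alpha=\alpha_2$ and $\eta=1/(bp)$.
4. Take $D$ from (T3) with $\lambda=\alpha'/(28\Delta)$. Put
$$D_1=D^{(k+2)(q+1)},\qquad L=2(D_1+1)^{K+1},\qquad C_1=72k\Delta D_1.$$

Now let $n\ge w\ge1$. Let $\Gamma$ be a graph from (T3) on $M=O(n/w)$ vertices, where $\alpha'M/(56\Delta)\ge2n/w$. Let $m$ be the least positive integer satisfying
$$m\ge L^{K\Delta-1}/\alpha',\qquad m^{1/b}\ge2K,\qquad m^{(1-5/b)N}\ge C_1w.\tag{4}$$
Then $m^N=O(w^{b/(b-5)})$.

### 4.2 The host graph

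Let $\mathcal W=[m]^{\{0,1,\dots,N\}}$ and
$$V(G)=V(\Gamma)\times\mathcal T\times\mathcal W.$$
Two distinct vertices $(g,t,x)$ and $(g',t',x')$ are adjacent if $\mathrm{dist}_\Gamma(g,g')\le2q+2$ and the words $x,x'$ differ in at most $4N/b+1$ coordinates. Since $N\ge b$,
$$|V(G)|=O\big(Mm^{(1+1/b)N}\big)=O\big(nw^{6/(b-5)}\big),\qquad\Delta(G)=O\big(m^{5N/b}\big)=O\big(w^{5/(b-5)}\big).$$
So $G$ has the required order and maximum degree.

Fix a $q$-colouring $\chi$ of $E(G)$. Extend it arbitrarily to all unordered pairs of vertices, including pairs of equal vertices. We will check at the end that our embedding uses only edges of $G$.

For $g\in V(\Gamma)$, $t\in\mathcal T$, $z\in[m]^N$ and $y\in\mathcal W$, write $\langle g,t,z,y\rangle$ for the vertex $(g,t,x)$ with
$$x_j=\begin{cases}y_j&\text{if }j=0\text{ or }t\text{ masks }j,\\ z_j&\text{otherwise.}\end{cases}$$

### 4.3 Choosing the colour

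Map the complete $R$-ary tree of depth $q+1$ randomly to $\Gamma$. Send the root to a uniform vertex, and send each other node independently to a uniform neighbour of the image of its parent. Let $g_\ell$ be the image of the leaf $\ell$. Independently choose a uniform $z\in[m]^N$ and, for every leaf $\ell$, uniform $t_\ell\in\mathcal T$ and $y_\ell\in\mathcal W$.

Through the vertices $\langle g_\ell,t_\ell,z,y_\ell\rangle$, the colouring $\chi$ induces a colouring of the pairs of leaves. By Lemma 7 and averaging, there are a colour $c$ and a fixed $2k$-tuple of leaves, of some shape $(i,i')$, that is monochromatic in colour $c$ with probability at least $2\alpha_1$.

We next describe the distribution of the images of this tuple in $\Gamma$. Number the neighbours of each vertex of $\Gamma$. A word $\pi$ over $[D]$ then specifies a walk from any vertex $o$, whose endpoint we denote by $o\pi$.

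A *cluster* is a tuple $(o,\pi_1,\dots,\pi_k)$ with $o\in V(\Gamma)$ and $\pi_a\in[D]^{q+1-i'}$. Its *tokens* are $o\pi_1,\dots,o\pi_k$.

A *link* is a tuple $e=(o,\pi_0,\pi_1,\dots,\pi_{2k})$ with $o\in V(\Gamma)$, $\pi_0\in[D]^{2(i'-i)}$ and all other $\pi_a\in[D]^{q+1-i'}$. It joins its left cluster $(o,\pi_1,\dots,\pi_k)$ to its right cluster $(o\pi_0,\pi_{k+1},\dots,\pi_{2k})$. Let $g_1(e),\dots,g_{2k}(e)$ be the tokens of the left cluster followed by those of the right cluster. Any two of them are at distance at most $2q+2$ in $\Gamma$.

Let $E$ be the set of links. By reversibility of the random walk on $\Gamma$, the images of our fixed tuple of leaves are distributed as $(g_1(e),\dots,g_{2k}(e))$ for uniform $e\in E$.

The links are the edges of a regular bipartite multigraph $\Lambda$ between two copies of the set of clusters. Its degree is at most $D_1$, and each side has at least $M$ vertices. Its biadjacency matrix is the tensor product of an all-ones matrix with the $2(i'-i)$-th power of the adjacency matrix of $\Gamma$. So its second singular value is at most $\lambda$ times its degree.

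Call two links *close* if they have endpoints at distance at most $K$ in $\Lambda$. Each link is close to at most $L$ links.

### 4.4 Fixing the masks

Consider triples $(e,z,\mathbf y)$, where $e\in E$, $z\in[m]^N$, and $\mathbf y=(y_{a,t})$ is an array of elements of $\mathcal W$ indexed by $[2k]\times\mathcal T$. Let $\mathcal R(e,z,\mathbf y)$ be the set of $(t_1,\dots,t_{2k})\in\mathcal T^{2k}$ for which all pairs among
$$\langle g_a(e),t_a,z,y_{a,t_a}\rangle,\qquad a\in[2k],$$
have colour $c$. By §4.3, the average density of $\mathcal R(e,z,\mathbf y)$ is at least $2\alpha_1$. So it has density at least $\alpha_1$ for at least an $\alpha_1$-fraction of the triples.

Apply Lemma 9 to each such triple. There are at most $b^{N|V(F)|}2^Nd^N$ possible outputs. Hence one output $(\tau,J,\kappa)$ works for at least an $\alpha_2$-fraction of all triples. Fix this output. By averaging, we can also fix values $z_j=z_j^*$ for $j\notin J$ without decreasing this fraction.

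We obtain a set
$$A\subseteq E\times[m]^J\times\mathcal W^{[2k]\times\mathcal T}$$
of density at least $\alpha_2$ with the following property. For every $(e,z,\mathbf y)\in A$, with $z$ completed by the values $z_j^*$, and for every edge $uv$ of $F$,
$$\chi\Big(\big\langle g_{a(u)}(e),\tau(u),z,y_{a(u),\tau(u)}\big\rangle,\ \big\langle g_{a(v)}(e),\tau(v),z,y_{a(v),\tau(v)}\big\rangle\Big)=c.\tag{5}$$

Apply Lemma 5 to $A$, listing the $|J|$ factors $[m]$ first and the $2kb^N$ factors $\mathcal W$ afterwards. Here $P=m^p$, which is large enough by (4), and $P^{-\eta}=m^{-1/b}$. We obtain sets $A_0,\dots,A_h=A$, where $A_0\subseteq E$ has density at least $\alpha'$, with the following property.

> **(E)** For $1\le l\le h$, the common extensions of any at most $K\Delta$ tuples of $A_{l-1}$ with pairwise close links form a set of density at least $m^{-1/b}$.

Nothing so far depends on the graph to be embedded. We now embed an arbitrary $H\in\mathcal C$, with at most $n$ vertices and treewidth at most $w$, in colour $c$.

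### 4.5 Assigning tokens and masks to $H$

Take a tree $T$ and bags from (T1). By Lemma 8 with $s=7\Delta$, there is a copy of $T$ in $\Lambda$ using only links of $A_0$. Each bag is thereby assigned its own vertex of $\Lambda$, which is a left or a right cluster.

Properly colour $H$ with colours in $[k]$. Suppose $v$ has colour $l$. Let $g(v)$ be the $l$-th token of the cluster of its bag. Put $a(v)=l$ if this is a left cluster, and $a(v)=k+l$ otherwise. Then $a$ is a proper colouring of $H$.

A vertex of $\Gamma$ is a token of at most $2kD_1$ vertices of $\Lambda$. Therefore
$$\text{each vertex of }\Gamma\text{ equals }g(v)\text{ for at most }C_1w\text{ vertices }v.\tag{6}$$

For each edge $\xi$ of $H$, choose an edge of $T$ whose two bags together contain both ends of $\xi$. Let $e(\xi)\in A_0$ be the corresponding link. Then
$$g(v)=g_{a(v)}(e(\xi))\quad\text{for both ends }v\text{ of }\xi.\tag{7}$$

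Take $X_1,\dots,X_d$ from Lemma 4. Define a homomorphism $\psi:H\to F$, in increasing order of $a(v)$, by
$$\psi(v)=\Big(a(v),\ \{l\in[d]:v\in X_l\},\ \{\psi(u):uv\in E(H),\ a(u)<a(v)\}\Big).$$
Give $v$ the mask $t_v=\tau(\psi(v))$.

For $j\in J$, a *$j$-cell* is a component of the subgraph of $H$ induced by the vertices $v$ for which $t_v$ does not mask $j$. By (M3), these vertices lie outside $X_{\kappa(j)}$. So each $j$-cell has at most $K$ vertices.

Each edge of $H$ meets at most one $j$-cell. A given cell meets at most $K\Delta$ edges. The links of these edges are pairwise close, because the bags meeting the cell are at pairwise distance less than $K$ in $T$.

### 4.6 Choosing the letters

For each edge $\xi$ of $H$, we extend $e(\xi)\in A_0$ to a tuple of $A$. We treat the factors in order, for all edges together, so that after $l$ factors every tuple lies in $A_l$.

- **At the factor $j\in J$.** For each $j$-cell $Y$, choose a common extension $z_{j,Y}\in[m]$ of the tuples of the edges meeting $Y$, and extend them by it. We say that the vertices of $Y$ *receive* this letter. Extend each other tuple in any permitted way.
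- **At the factor $(a,t)$.** For each $v$ with $(a(v),t_v)=(a,t)$, choose a common extension $y_v\in\mathcal W$ of the tuples of the edges at $v$, and extend them by it. No edge has two such ends. Extend each other tuple in any permitted way.

By (E), each $z_{j,Y}$ and each $y_v$ can be chosen from a set of density at least $m^{-1/b}$. If no edges are involved, every value is available. We use this freedom to make the embedding injective.

At any stage, call $u$ and $v$ *twins* if $g(u)=g(v)$, $t_u=t_v$, and they have received the same letters at all completed factors $j\in J$. Put $\rho=m^{1-2/b}$. By (4) and (6), every twin class initially has size at most
$$C_1w\le m^{(1-5/b)N}\le\rho^{(1-3/b)N}.$$

At the factor $j\in J$, treat the $j$-cells one at a time. Let $Z$ be a twin class, as it stood before this factor, whose common mask does not mask $j$. Call a letter *full for $Z$* if more than $K|Z|/m^{1-1/b}$ members of $Z$ have already received it at this factor. Fewer than $m^{1-1/b}/K$ letters are full for $Z$.

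A cell meets at most $K$ classes and has at least $m^{1-1/b}$ available letters. So we can give it a letter that is not full for any class it meets. This adds at most $K$ recipients of that letter. At the end of this factor, $Z$ has therefore split into classes of size at most
$$\frac{K|Z|}{m^{1-1/b}}+K\le\max\{|Z|/\rho,\ 2K\},$$
where we used $m^{1/b}\ge2K$.

By (M2), each vertex receives a letter at no fewer than $|J|-2N/b=(1-3/b)N$ factors. So after all factors $j\in J$, every twin class has size at most $2K$.

When we choose $y_v$, the available words take at least $m^{1-1/b}\ge2K$ distinct values in coordinate $0$. We can thus ensure that distinct twins $u,v$ have $(y_u)_0\ne(y_v)_0$.

### 4.7 The embedding

Define $\varphi(v)=(g(v),t_v,x(v))$, where
$$x(v)_j=\begin{cases}(y_v)_j&\text{if }j=0\text{ or }t_v\text{ masks }j,\\ z_{j,Y}&\text{if }j\in J\text{ and }v\text{ lies in the }j\text{-cell }Y,\\ z_j^*&\text{otherwise.}\end{cases}$$

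If $\varphi(u)=\varphi(v)$, then $u$ and $v$ are twins with $(y_u)_0=(y_v)_0$, so $u=v$. Thus $\varphi$ is injective.

Let $\xi=uv$ be an edge of $H$, and let $(e(\xi),z,\mathbf y)\in A$ be its completed tuple. By (7) and the construction,
$$\varphi(v)=\langle g_{a(v)}(e(\xi)),t_v,z,y_{a(v),t_v}\rangle,$$
and likewise for $u$. Since $\psi(u)\psi(v)$ is an edge of $F$, equation (5) gives $\chi(\varphi(u),\varphi(v))=c$.

It remains to check that this pair is an edge of $G$. The vertices $g(u)$ and $g(v)$ are tokens of one link, so they are at distance at most $2q+2$. The words $x(u)$ and $x(v)$ can differ only in coordinate $0$ and in coordinates masked by $t_u$ or $t_v$. By (M2), there are at most $4N/b+1$ such coordinates.

Hence $\varphi$ embeds $H$ in $G$ in colour $c$. This proves Theorem 1. ∎

## 5. Proof of Proposition 3

We adapt the counting argument of Rödl and Szemerédi [19]. For large even $h$, there are at least $h^{h/3}$ non-isomorphic connected cubic graphs on $h$ vertices; see [3]. Take one of each and replace every edge by a path with $\ell$ edges. Let $H_{h,\ell}$ be the disjoint union of the resulting graphs, and let $n$ be its order. We claim that
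$$\hat r_2(H_{h,\ell})>Dn/100,\qquad\text{where }D=h^{1/(12\ell)}.\tag{8}$$

Let $G$ have at most $Dn/100$ edges and no isolated vertices, so that $|V(G)|\le Dn/50$. The set $U$ of vertices of degree greater than $D$ has size at most $n/50$.

Each component of $H_{h,\ell}$ has $3h\ell/2$ edges, so it can be traced by a walk of length $3h\ell$ from any of its vertices. Hence each vertex of $G-U$ lies in copies, inside $G-U$, of at most $D^{3h\ell}=h^{h/4}$ of the components. By averaging, there is a component $H_0$ whose copies in $G-U$ together cover a set $W$ with
$$|W|\le|V(G)|\,h^{-h/12}\le n/50.$$

Colour the edges meeting $U\cup W$ red, and all other edges blue. The blue graph contains no copy of $H_0$. The red graph has a vertex cover of size at most $n/25$, whereas every vertex cover of $H_{h,\ell}$ has size at least $n/3$. This proves (8).

Since $\mathrm{tw}(H_{h,\ell})\le h$, taking $\ell=1$ proves (b).

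For (a), let $\ell=\ell(h)\to\infty$ so slowly that
$$h^{1/(12\ell)}\big/\max_{w\le h}f(w)\to\infty.$$
Let $\mathcal C$ consist of all induced subgraphs of the graphs $H_{h,\ell(h)}$. By (8), it remains only to check that $\mathcal C$ is hyperfinite.

Fix an integer $t\ge1$. Components arising from values of $h$ with $\ell(h)\le2t$ have bounded order. Any other component of order $p>t$ contains at most $p/t$ vertices of the original cubic graph, because the balls of radius $t$ around them are disjoint and each has more than $t$ vertices. Deleting these vertices leaves paths. Deleting at most $p/t$ further vertices leaves components of order at most $t$. As $t$ is arbitrary, $\mathcal C$ is hyperfinite. ∎
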